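\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}{Problem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title{Two particles determine the second largest eigenvalue of a block shuffle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\flushleft\large\bf Abstract}
A weighted hypergraph on $n$ vertices defines a weighted Cayley graph on $S_n$, the block shuffle, in which one chooses a hyperedge and permutes its vertices uniformly. Extending Aldous' conjecture, Caputo conjectured that the spectral gap of this graph equals the gap $\gamma$ of a single particle. We prove that, for all $n$ larger than an absolute constant and all weighted hypergraphs, the conjectured inequality holds in every nontrivial irreducible representation except possibly $(n-2,2)$. Hence the gap of the block shuffle is exactly that of two indistinguishable particles. We also show that it is $(1-o(1))\gamma$, uniformly in the hypergraph. For large $n$ it is exactly $\gamma$ whenever hyperedges of different sizes share at most one vertex, in particular for all linear and all uniform hypergraphs. For every $n$, a bounded number of particles determines the gap.

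\begin{flushleft}
\textbf{Keywords:} Cayley graph; Second largest eigenvalue; Aldous' conjecture; Hypergraph; Block shuffle
\end{flushleft}
\textbf{AMS Classification:} 05C50, 20C30, 60J10

\section{Introduction}\label{s-1}
Let $G$ be a finite graph with nonnegative edge weights, loops being allowed, and let $\lambda_1(G)\geq\lambda_2(G)\geq\cdots$ be the eigenvalues of its adjacency matrix. If $G$ is regular, then its \emph{spectral gap} $\lambda_1(G)-\lambda_2(G)$ coincides with its \emph{algebraic connectivity}, the second smallest eigenvalue of its Laplacian. The divisor matrix of an equitable partition of $G$ gives some of the eigenvalues of $G$. The difficulty in determining $\lambda_2(G)$ is usually to show that a small partition already gives it.

A Cayley graph on the symmetric group $S_n$ has an equitable partition which records the position of one symbol, or \emph{particle}. Aldous conjectured that this partition gives $\lambda_2$ whenever the generators are transpositions. The complete graph and the star had been treated in \cite{DS} and \cite{FOW}. Caputo, Liggett and Richthammer \cite{CLR} proved the conjecture for arbitrary weights by means of their octopus inequality. For other generators, Chung and Tobin \cite{CT} determined $\lambda_2$ for the reversal graph, Huang and Huang \cite{HH} did so for three Cayley graphs on $A_n$ generated by $3$-cycles, and Parzanchevski and Puder \cite{PP} studied conjugacy classes. These results concern generating sets with a great deal of structure. An extension which keeps the arbitrary geometry of Aldous' conjecture was proposed by Caputo, as follows.

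A \emph{weighted hypergraph} on $[n]=\{1,\ldots,n\}$ is a family $c=(c_B)$ of nonnegative numbers indexed by the sets $B\subseteq[n]$ with $|B|\geq2$. Its \emph{hyperedges} are the sets with $c_B>0$. Let $P_B$ be the average, in the group algebra, of all permutations of $B$, and put $Q_B=1-P_B$. The \emph{block shuffle} $\mathrm{Cay}(S_n,c)$ is the weighted Cayley graph with adjacency operator $\sum_Bc_BP_B$. It is regular of degree $|c|=\sum_Bc_B$ and has Laplacian $L=\sum_Bc_BQ_B$. For a partition $\alpha$ of $n$, let $\mu(\alpha)$ be the least eigenvalue of $L$ on the irreducible module $S^\alpha$, and call $n-\alpha_1$ the \emph{level} of $\alpha$. Then
$$\lambda_2(\mathrm{Cay}(S_n,c))=|c|-\min_{\alpha\neq(n)}\mu(\alpha).$$
The modules of level at most $k$ are those which occur in the motion of $k$ labelled particles. In particular, $\gamma=\mu(n-1,1)$ is the algebraic connectivity of the graph on $[n]$ in which $\{i,j\}$ has weight $\sum_{B\ni i,j}c_B/|B|$.

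Caputo's conjecture (see \cite{Cesi}, \cite[Conjecture 1.7]{BC} and \cite{AKP}) states that $\mu(\alpha)\geq\gamma$ for all $c$ and all $\alpha\neq(n)$. Bristiel and Caputo \cite{BC} proved it when $c_B$ depends only on $|B|$. Alon, Kozma and Puder \cite{AKP} proved it when all hyperedges contain a common set and have at most two further vertices, when they all have size at least $n-1$, and for certain tree-like hypergraphs. For graphs, Alon \cite{Alon} recently showed that $\mu(\alpha)/\gamma$ grows at least linearly with the level, up to level $n/2$. There is no such margin for hypergraphs: if $[n]$ is the only hyperedge, then $\mu(\alpha)=\gamma$ for all $\alpha\neq(n)$. For the related models in which a continuous mass is redistributed inside a hyperedge, Caputo, Quattropani and Sau \cite{CQS} proved that two particles determine the gap, as conjectured by Alon and Puder \cite{AP}. They record Caputo's conjecture as open.

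In this paper we prove a two-particle theorem for the block shuffle itself. There is an absolute constant $n_0$ such that, for every $n\geq n_0$ and every weighted hypergraph on $[n]$,
$$\mu(\alpha)\geq\gamma\qquad\text{for all }\alpha\neq(n),\,(n-2,2).$$
Thus $\lambda_2$ is always given by the equitable partition with $\binom n2$ cells which records the unordered positions of two symbols. We further show that
$$\Big(1-\frac{\log(12\log n)}{\log n}\Big)\gamma\ \leq\ |c|-\lambda_2(\mathrm{Cay}(S_n,c))\ \leq\ \gamma,$$
with equality on the right if any two hyperedges of different sizes share at most one vertex (Theorem \ref{thm-3}). Above an absolute level $k_0$, the inequality $\mu(\alpha)\geq\gamma$ holds for every $n$ (Theorem \ref{thm-1}). We do not settle the whole conjecture. The exact inequality for $(n-2,2)$ on a general hypergraph remains open, as do the values $n<n_0$, and we have not computed $k_0$ or $n_0$.

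The proofs use neither the octopus inequality nor the theorem of \cite{CLR}. We regard an eigenvector as a multilinear form and study it where it is largest. Several ingredients have earlier sources. Controlling polynomials of higher degree by the variance of an averaging process \cite{AL} is in the spirit of \cite{CQS}. Lemma \ref{lem-2-3} is a quantitative form of a theorem of Banach \cite{Banach} and of its equality case \cite{HKW}. Claim 1 below is a stationarity argument of Kempf--Ness type \cite{KN}. Lemma \ref{lem-3-1} was suggested by the negative dependence of the exclusion process \cite{BBL}, and Lemma \ref{lem-4-3} uses the network reduction which also appears in \cite{CLR}.

The paper is organized by level. Section \ref{s-2} treats all sufficiently large levels. Section \ref{s-3} treats each fixed level $k\geq3$ for large $n$. Section \ref{s-4} deals with level two and collects the results.

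\section{The eigenvalues of large level}\label{s-2}
In this section we prove that $\mu(\alpha)\geq\gamma$ when the level of $\alpha$ exceeds an absolute constant. We begin with notation and two lemmas which are needed throughout the paper.

We write $b=|B|$ and $\tau_B=1/b-1/n$. Let $H$ be a finite-dimensional complex Hilbert space and let $x=(x_i)\in H^n$. Denote by $\bar x_B$ the mean of $x$ on $B$, and by $p_Bx$ the vector obtained by replacing $x_i$ with $\bar x_B$ for all $i\in B$. Put
$$V_B(x)=|x-p_Bx|^2=\frac1b\sum_{\{i,j\}\subseteq B}|x_i-x_j|^2,\qquad V=V_{[n]},\qquad \bar x=\bar x_{[n]}.$$
Then $V(\zeta\one_B)=b^2\tau_B|\zeta|^2$ for $\zeta\in H$, and
\begin{equation}\label{equ-1}
V(p_Bx)=V(x)-V_B(x)=\sum_{i\notin B}|x_i-\bar x|^2+b|\bar x_B-\bar x|^2.
\end{equation}
The definition of $\gamma$, applied to each coordinate of $H$, gives
\begin{equation}\label{equ-2}
\sum_Bc_BV_B(x)\geq\gamma V(x).
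\end{equation}

\begin{lem}\label{lem-2-1}
If $|x_i|\leq h_i$ for all $i$, then $V(p_Bx)\leq4V(p_Bh)+6\tau_B(\sum_ih_i)^2$.
\end{lem}
\begin{proof}
From $p_Bx=x\one_{[n]\setminus B}+\bar x_B\one_B$ we get $V(p_Bx)\leq2\sum_{i\notin B}h_i^2+2\tau_B(\sum_ih_i)^2$. By (\ref{equ-1}), $\sum_{i\notin B}h_i^2\leq2V(p_Bh)+2(n-b)\bar h^2$. Finally, $(n-b)/n^2\leq\tau_B$.
\end{proof}

We identify multilinear forms with linear functionals on tensors. The norm $\|F\|$ of a form is the maximum of $|F|$ on tuples of unit vectors. A $k$-linear form $F$ on $H^n$ is called \emph{harmonic} if it vanishes whenever one argument is constant, and whenever two arguments are supported on one and the same vertex. Such a form satisfies $|F(\theta_1\otimes\cdots\otimes\theta_k)|\leq\|F\|\prod_aV(\theta_a)^{1/2}$. The group $S_n$ acts diagonally on $(H^n)^{\otimes k}$.

For $D\subseteq[n]$ and vectors $(z_a)_{a\in A}$ in $H^n$, M\"obius inversion over the set partitions $\pi$ of $A$ gives
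\begin{equation}\label{equ-3}
\sum_{\substack{(i_a)\in D^A\\ \text{distinct}}}\ \bigotimes_{a\in A}z_a(i_a)=\sum_\pi m(\pi)\bigotimes_{J\in\pi}\Big(\sum_{i\in D}\bigotimes_{a\in J}z_a(i)\Big),
\end{equation}
where $m(\pi)=\prod_{J\in\pi}(-1)^{|J|-1}(|J|-1)!$, so that $\sum_\pi|m(\pi)|=|A|!$. Note also that $\sum_i\prod_{a\in J}|z_a(i)|\leq\prod_{a\in J}|z_a|$ when $|J|\geq2$.

\begin{lem}\label{lem-2-2}
If $F$ is harmonic, then
$$|F(P_B(\theta_1\otimes\cdots\otimes\theta_k))|\leq e^kk!\,\|F\|\prod_{a=1}^k\Big(V(p_B\theta_a)^{1/2}+\big(\tau_BV_B(\theta_a)\big)^{1/2}\Big).$$
\end{lem}
\begin{proof}
Write $\theta_a=p_B\theta_a+z_a$ and expand. Consider the term in which $z_a$ is chosen exactly for $a\in A$, and let $s=|A|$. The other factors are invariant under permutations of $B$, so $P_B$ acts only on $\bigotimes_{a\in A}z_a$. Since $F$ ignores repeated vertices, the term vanishes if $s>b$.

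Suppose $s\leq b$. At every tuple of distinct vertices of $B$, the coefficient of $P_B\bigotimes_{a\in A}z_a$ is the tensor (\ref{equ-3}) with $D=B$, divided by $b(b-1)\cdots(b-s+1)\geq(b/e)^s$. As $z_a$ sums to zero on $B$, partitions with a singleton contribute nothing. So (\ref{equ-3}) is a sum of products $\bigotimes_a\zeta_a$ with $\sum\prod_a|\zeta_a|\leq s!\prod_a|z_a|$. Inside $F$, each product may be replaced by $\bigotimes_a(\zeta_a\one_B)$. Hence the term has modulus at most
$$e^ss!\,\|F\|\prod_{a\in A}\tau_B^{1/2}|z_a|\prod_{a\notin A}V(p_B\theta_a)^{1/2}.$$
Summing over $A$ proves the lemma.
\end{proof}

In the rest of this section, $u_i$ denotes a unit vector of $\C^d$ and $x_i=u_iu_i^*$. Matrices carry the Hilbert--Schmidt norm $|\cdot|$ and the operator norm $\|\cdot\|$. Thus
$$V_{\{i,j\}}(x)=1-|\langle u_i,u_j\rangle|^2=|u_i\wedge u_j|^2\leq1,$$
and $V_\Delta(x)\leq2$ for a triple $\Delta$. We also write $u$ for $\bigotimes_iu_i$, on which permutations act by permuting the factors.

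\begin{lem}\label{lem-2-3}
There is an absolute constant $0<\beta\leq1/2$ with the following property. If $\Phi$ is a symmetric multilinear form in the variables $(u_i)_{i\in B}$, and $\Delta_1,\ldots,\Delta_s$ are disjoint triples in $B$, then
$$|\Phi(u)|\leq\|\Phi\|\prod_{r=1}^s\big(1-\beta V_{\Delta_r}(x)\big).$$
\end{lem}
\begin{proof}
By fixing the triples one at a time, it suffices to treat a trilinear form of norm $1$. Let $v,v'$ be unit vectors at angle $\phi\in[0,\pi/2]$, with phases chosen so that $\langle v,v'\rangle=\cos\phi$. Let $w_\pm$ be unit vectors in the directions of $v\pm v'$. Then
\begin{equation}\label{equ-4}
\begin{aligned}
\Phi(v,v',\cdot)&=\cos^2\tfrac\phi2\,\Phi(w_+,w_+,\cdot)-\sin^2\tfrac\phi2\,\Phi(w_-,w_-,\cdot),\\
\tfrac12(vv^*+v'v'^*)&=\cos^2\tfrac\phi2\,w_+w_+^*+\sin^2\tfrac\phi2\,w_-w_-^*.
\end{aligned}
\end{equation}
Let $\psi(\phi)\leq1$ be the maximum of $|\Phi(v,v,v')|$ over all pairs at angle $\phi$. The first identity gives
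$$1-\psi(\phi)\geq\cos^2\tfrac\phi2\,\big(1-\psi(\tfrac\phi2)\big)+\sin^2\tfrac\phi2\,\big(1-\psi(\tfrac{\pi-\phi}2)\big).$$

If $w\perp v$ is a unit vector, then the polynomial $\Phi((v+zw)^{\otimes3})$ is bounded by $(1+|z|^2)^{3/2}$. Cauchy's estimate on the circle $|z|^2=1/2$ yields $|\Phi(v,v,w)|\leq\sqrt3/2$. So $\psi(\frac{\pi-\phi}2)\leq\sin\frac\phi2+\frac{\sqrt3}2\leq0.97$ for $\phi\leq\pi/16$. For arbitrary $\phi$ we obtain
$$1-\psi(\phi)\geq\tfrac18\big(1-\psi(\tfrac\phi8)\big)\geq\tfrac{0.03}8\sin^2\tfrac\phi{16}\geq4\beta\sin^2\phi$$
with an absolute $\beta>0$. Applying both identities (\ref{equ-4}) to $u_1,u_2$ now gives
$$1-|\Phi(u_1,u_2,u_3)|\geq4\beta\Big(1-\tfrac12\mathrm{tr}\big((x_1+x_2)x_3\big)\Big)=\beta\big(|x_1-x_3|^2+|x_2-x_3|^2\big).$$
The right side is at least $\beta V_{\{1,2,3\}}(x)$.
\end{proof}

Let $\alpha$ have $d$ rows and level $k$. We realize $S^\alpha$ as a space of multilinear forms in $u_1,\ldots,u_n\in\C^d$, namely the span of the products
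$$\prod_{J}\det\big(u_i(r)\big)_{i\in J,\ 1\leq r\leq|J|},$$
where $J$ runs over the columns of a tableau of shape $\alpha$. These are the usual polytabloids \cite{Sagan}. Every $f\in S^\alpha$ satisfies
\begin{equation}\label{equ-5}
f(Ru_1,\ldots,Ru_n)=\prod_rR_{rr}^{\alpha_r}\cdot f(u_1,\ldots,u_n)\qquad\text{for lower triangular }R.
\end{equation}
Write $u_i=(a_i,y_i)\in\C\oplus\C^{d-1}$ and $\rho_i=|y_i|^2$. The next lemma handles a set $B$ which carries almost all of the variance.

\begin{lem}\label{lem-2-4}
Let $k$ exceed a suitable absolute constant, and let $f\in S^\alpha$ have norm $1$. Suppose that $V(x)\geq k/2$, $\sum_i\rho_i\leq2k$ and $\eta:=V(p_Bx)\leq k^{-10}$. Then $|f(P_Bu)|\leq\eta^{k/4}$.
\end{lem}
\begin{proof}
We first show that $\tau_B\leq2\eta$. We have $|x_i|=1$, $|\bar x|^2=1-V(x)/n$ and $|\bar x_B|^2=1-(V(x)-\eta)/b$. The distance between two points of the unit ball is at least half the difference of their squared norms. If $b\geq n/2$, then $|x_i-\bar x|\geq1/n$, and (\ref{equ-1}) gives $\eta\geq(n-b)/n^2\geq\tau_B/2$. If $b<n/2$, then $|\bar x_B-\bar x|\geq1/b$, and (\ref{equ-1}) gives $\eta\geq1/b\geq\tau_B$.

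By (\ref{equ-5}), the polynomial $\theta\mapsto f((1,\theta_1),\ldots,(1,\theta_n))$ on $(\C^{d-1})^n$ is homogeneous of degree $k$ and is unchanged by adding a constant to $\theta$. It has degree at most one in each $\theta_i$. So it equals $F(\theta^{\otimes k})$ for a symmetric harmonic form $F$. It is bounded by $e^{|\theta|^2/2}$, hence, by homogeneity, by $(e/k)^{k/2}|\theta|^k$. The polarization formula gives $\|F\|\leq\frac{k^k}{k!}(e/k)^{k/2}\leq1$.

We may assume that all $a_i\geq0$. Write
$$u_i=a_i\,(1,y_i/a_i)\quad\text{if }a_i\geq\tfrac12,\qquad u_i=\tfrac{1+a_i}2(1,y_i)-\tfrac{1-a_i}2(1,-y_i)\quad\text{if }a_i<\tfrac12.$$
Expanding, we find a $\theta$ with $|f(P_Bu)|\leq|F(P_B\theta^{\otimes k})|$, $|\theta_i|\leq2|y_i|$ and $|\theta_i-a_iy_i|\leq2\rho_i$. Both $a_iy_i$ and $1-\rho_i$ consist of entries of $x_i$, so $V(p_B(ay))\leq\eta$ and $V(p_B\rho)\leq\eta$. Lemma \ref{lem-2-1}, applied to $\theta-ay$, now gives $V(p_B\theta)=O(k^2\eta)$. Also $\tau_BV_B(\theta)\leq16k\eta$. By Lemma \ref{lem-2-2}, $|f(P_Bu)|\leq(Ck^4\eta)^{k/2}$ with $C$ absolute, and this is at most $\eta^{k/4}$.
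\end{proof}

Lemma \ref{lem-2-3} has no analogue for pairs, so we exchange most pairs for triples.

\begin{lem}\label{lem-2-5}
There are a matching $M$ on $[n]$ and weights $w_\Delta\geq0$ on triples such that, with $e$ running over pairs,
$$\sum_\Delta w_\Delta Q_\Delta\preceq\frac12\sum_ec_eQ_e\qquad\text{and}\qquad32\sum_\Delta w_\Delta V_\Delta\geq\sum_{e\notin M}c_eV_e.$$
The first inequality holds in every unitary representation.
\end{lem}
\begin{proof}
Let $W_i=\sum_jc_{ij}$, and let $M$ consist of the pairs with $c_{ij}>\frac12\max\{W_i,W_j\}$. This is a matching. For every $i$ with $W_i>0$ and every pair $\{j,l\}\not\ni i$, add $c_{ij}c_{il}/(8W_i)$ to the weight of $\{i,j,l\}$. In the nontrivial irreducible representations of $S_3$, the eigenvalues of $Q_{ij}+Q_{il}$ are $\frac12,\frac32$ and $2$. So $Q_{ijl}\preceq2(Q_{ij}+Q_{il})$, which gives the first inequality. Since $V_{ijl}\geq\frac12(V_{ij}+V_{il})$, we have
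$$\sum_\Delta w_\Delta V_\Delta\geq\frac1{16}\sum_{i:\,W_i>0}\sum_jc_{ij}\Big(1-\frac{c_{ij}}{W_i}\Big)V_{ij},$$
which gives the second.
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{thm-1}
There is an absolute constant $k_0$ such that $\mu(\alpha)\geq\gamma$ for every $n$, every weighted hypergraph on $[n]$ and every partition $\alpha$ of level at least $k_0$.
\end{thm}
\begin{proof}
Let the level $k$, and hence $n$, be large. Take $M$ and $w$ from Lemma \ref{lem-2-5}, and set
$$L'=\sum_{|B|\geq3}c_BQ_B+\sum_\Delta w_\Delta Q_\Delta+\frac12\sum_{e\in M}c_eQ_e\preceq L.$$
Let $\mu'\leq\mu(\alpha)$ be the least eigenvalue of $L'$ on $S^\alpha$. Choose $f\in S^\alpha$ with $\|f\|=1$ and $f(L'\xi)=\mu'f(\xi)$ for all tensors $\xi$.

For $N\subseteq M$, put $P_N=\prod_{e\in N}P_e$ and $\Psi_N(x)=\sum_{e\in N}V_e(x)$. Let $\eps=16/k$, and fix $N\subseteq M$ and $u$ which maximize
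$$|f(P_Nu)|\,\exp(\eps\Psi_N(x)).$$
Write $m=|f(P_Nu)|$ and $\Psi=\Psi_N(x)$. The maximum is at least $1$, as one sees by taking $N=\emptyset$.

\vspace{0.2cm}
\noindent\textbf{Claim 1.} We have $k/2\leq V(x)\leq4k$, $\sum_i\rho_i\leq2k$ and $m\geq e^{-64}$.
\begin{proof}
Put $X=\sum_ix_i$ and $\Lambda=\mathrm{diag}(\alpha_1,\ldots,\alpha_d)$. Given a Hermitian matrix $Y$, choose a lower triangular $R$ with $R+R^*=2Y$, and replace each $u_i$ by $e^{sR}u_i/|e^{sR}u_i|$. By (\ref{equ-5}), the derivative of $\log|f(P_Nu)|$ at $s=0$ is $\mathrm{tr}(Y(\Lambda-X))$. The derivative of $|u_i\wedge u_j|^2$ has modulus at most $8\|Y\||u_i\wedge u_j|^2$. So maximality implies $\|X-\Lambda\|\leq8\eps\Psi$.

Let $E_{11}$ be the projection on the first coordinate. Then $\Psi\leq V(x)\leq\sum_i|x_i-E_{11}|^2=2\sum_i\rho_i$, and $\sum_i\rho_i=n-X_{11}\leq k+8\eps\Psi$. It follows that $\sum_i\rho_i\leq2k$, $V(x)\leq4k$ and $\eps\Psi\leq64$, whence $m\geq e^{-64}$. Finally, $V(x)=n-|X|^2/n\geq n-\|X\|\geq k-512\geq k/2$.
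\end{proof}

We construct a random test vector $x'$ from $x$. Independently for each $\{i,j\}\in N$, give both vertices the value $x_i$ or both the value $x_j$, with equal probabilities. Then $\E V(x')=V(x)-2\Psi/n\geq k/4$. For every set $B$, define
$$t_B=\frac{\E V_B(x')}{\E V(x')}\in[0,1],\qquad\delta_B=1-\frac{|f(P_BP_Nu)|}m.$$
For $e\in N$ we have $\delta_e=t_e=0$. For $e\in M\setminus N$, comparison with $N\cup\{e\}$ gives $\delta_e\geq1-\exp(-\eps V_e(x))\geq8V_e(x)/k$. Thus
\begin{equation}\label{equ-6}
\delta_e\geq2t_e\qquad\text{for all }e\in M.
\end{equation}

Now fix $B$ with $b\geq3$. Call a pair of $N$ \emph{split} if exactly one of its vertices lies in $B$. Let $\sigma$ transpose each split pair independently with probability $1/2$, and put $v=\E V_B(\sigma x)$. Transposing the other pairs of $N$ does not affect $V_B$. Write $\Psi=\Psi'+\Psi''$, where $\Psi'$ is the contribution of the pairs contained in $B$. At two vertices which do not form a pair of $N$, the vector $x'$ has the same joint law as $x$ with all pairs of $N$ transposed at random. Hence
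\begin{equation}\label{equ-7}
\E V_B(x')=v-2\Psi'/b,\qquad\text{and so}\qquad t_B\leq4v/k.
\end{equation}

\vspace{0.2cm}
\noindent\textbf{Claim 2.} We have $1-\delta_B\leq\exp(-\kappa t_B)$, where $\kappa=\beta k/16$.
\begin{proof}
Let $N_1$ be the set of pairs of $N$ which meet $B$, and let $N_2=N\setminus N_1$. Clearly $\Psi'\leq v$. The values $(\sigma x)_i$, $i\in B$, are independent, and the one coming from a split pair $e$ has variance $V_e(x)/2$. Therefore $v\geq(1-1/b)\sum_{e\text{ split}}V_e(x)/2$, and $\Psi_{N_1}(x)\leq4v$.

We have $f(P_BP_Nu)=\E f(P_{N_2}P_B\sigma u)$. For fixed $\sigma$, regard $f(P_{N_2}P_B\sigma u)$ as a form in the factors indexed by $B$. It is symmetric. Changing these factors does not change $\Psi_{N_2}$, so by maximality its norm is at most $m\exp(\eps\Psi_{N_1}(x))\leq me^{4\eps v}$.

The average of $V_\Delta$ over all triples $\Delta\subseteq B$ is $2V_B/(b-1)$, and $\lfloor b/3\rfloor\geq(b-1)/4$. So there are disjoint triples $\Delta_r\subseteq B$ with $\sum_r\E V_{\Delta_r}(\sigma x)\geq v/2$. Lemma \ref{lem-2-3} and independence give
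$$1-\delta_B\leq e^{4\eps v}\prod_r\big(1-\beta\,\E V_{\Delta_r}(\sigma x)\big)\leq e^{4\eps v-\beta v/2}\leq e^{-\beta v/4}.$$
The claim follows from (\ref{equ-7}).
\end{proof}

\noindent\textbf{Claim 3.} We have $\delta_B\geq t_B$. If $b=3$, then $\delta_B\geq32t_B$.
\begin{proof}
If $b=3$, then $t_B\leq8/k$ and $\kappa t_B\leq1$, so Claim 2 gives $\delta_B\geq\kappa t_B/2\geq32t_B$. In general, Claim 2 gives $\delta_B\geq t_B$ if $t_B\leq1/2$, and also if $t_B>1/2$ and $1-t_B\geq e^{-\kappa/2}$. So suppose that $1-t_B<e^{-\kappa/2}$.

Put $\eta_\sigma=V(p_B\sigma x)$ and $\eta=\E\eta_\sigma=V(x)-v$. Since $V_{\{i,j\}}(x)\leq|x_i-\bar x|^2+|x_j-\bar x|^2$, equation (\ref{equ-1}) shows that $\Psi''\leq2\eta$. By (\ref{equ-7}),
$$4k(1-t_B)\geq\E V(x')-\E V_B(x')\geq\eta-2\Psi''/n\geq\eta/2.$$
The function $V(p_B\,\cdot\,)^{1/2}$ is a seminorm bounded by $|\cdot|$, so any two values of $\eta_\sigma^{1/2}$ differ by at most $(4\Psi'')^{1/2}\leq(8\eta)^{1/2}$. Therefore $\eta_\sigma\leq15\eta\leq120k(1-t_B)\leq k^{-10}$ for every $\sigma$. The same bound holds if other pairs of $N$ are transposed as well. By Claim 1 and Lemma \ref{lem-2-4},
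$$1-\delta_B\leq e^{64}\big(120k(1-t_B)\big)^{k/4}\leq e^{64}(1-t_B)^{k/8}\leq1-t_B.\qedhere$$
\end{proof}

Finally, take real parts in $\mu'=f(L'P_Nu)/f(P_Nu)$. By (\ref{equ-6}), Claim 3, Lemma \ref{lem-2-5} and (\ref{equ-2}),
$$\mu'\geq\sum_{|B|\geq3}c_Bt_B+32\sum_\Delta w_\Delta t_\Delta+\sum_{e\in M}c_et_e\geq\sum_Bc_Bt_B\geq\gamma.$$
This proves the theorem.
\end{proof}

\section{The eigenvalues of a fixed level $k\geq3$}\label{s-3}
In this section we follow an eigenvector along a random sequence of hyperedges. A form of degree $k\geq3$ should decay faster than the variance, which has degree two. The obstacle is that particles meeting in a hyperedge become correlated. The following lemma controls these correlations with a constant which does not depend on the number of steps. We write $e_i$ for the standard basis vectors of $\C^n$, and $e_I=e_{i_1}\otimes\cdots\otimes e_{i_j}$ for a tuple $I=(i_1,\ldots,i_j)$.

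\begin{lem}\label{lem-3-1}
Let $S$ be a tuple of $j$ distinct vertices, let $B_1,\ldots,B_t\subseteq[n]$, and put
$$\nu=P_{B_t}\cdots P_{B_1}e_S,\qquad h=p_{B_t}\cdots p_{B_1}\one_S.$$
Then $\nu$ is a linear combination of tensors $\theta_1\otimes\cdots\otimes\theta_j$ with $|\theta_a(i)|\leq h_i$ for all $a$ and $i$, and the moduli of the coefficients sum to at most $j!$.
\end{lem}
\begin{proof}
For $w_1,\ldots,w_n\in\mathbb R^j$, put $X_i=w_iw_i^T$ and define a tensor $\nu_w$ by
$$\nu_w(i_1,\ldots,i_j)=\det(w_{i_1},\ldots,w_{i_j})\prod_{a=1}^jw_{i_a}(a)=\sum_{\pi\in S_j}\mathrm{sgn}(\pi)\prod_{a=1}^jX_{i_a}(a,\pi(a)).$$
The entries of $X_i$ are bounded by $|w_i|^2$. So it suffices to show that $\nu$ is a convex combination of tensors $\nu_w$ with $|w_i|^2=h_i$ for all $i$. For $t=0$, put the standard basis of $\mathbb R^j$, in order, on the vertices of $S$, and put $0$ elsewhere. Then $\nu_w=e_S$.

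For the inductive step, note that $\nu_w(i_1,\ldots,i_j)$ is multilinear in $X_{i_1},\ldots,X_{i_j}$ and vanishes if two indices coincide. Hence a sum over distinct indices in $B$ may be extended to all indices in $B$. This shows that $P_B\nu_w$ depends on $(w_i)_{i\in B}$ only through $\sum_{i\in B}X_i$.

Suppose that $i,l\in B$, and that $|w_i|^2$ is above and $|w_l|^2$ below the mean squared norm on $B$. Replace $(w_i,w_l)$ by $(w_i\cos\phi+w_l\sin\phi,\,-w_i\sin\phi+w_l\cos\phi)$. This preserves $X_i+X_l$, and for some $\phi$ it makes $|w_i|^2$ equal to the mean. After finitely many such steps we reach $w'$ with $P_B\nu_{w'}=P_B\nu_w$ and with all norms on $B$ equal. Now $P_B\nu_{w'}$ is the average of $\nu_{\sigma w'}$ over the permutations $\sigma$ of $B$, and each $\sigma w'$ has the required norms.
\end{proof}

From now on we normalize $|c|=1$, so that $\gamma\leq1$. The next lemma strengthens (\ref{equ-2}) for the square of the variance.

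\begin{lem}\label{lem-3-2}
For every $x\in H^n$,
$$\sum_Bc_B\Big(V(p_Bx)^2+\frac{\tau_B}{12}V_B(x)V(x)\Big)\leq(1-\gamma)V(x)^2.$$
\end{lem}
\begin{proof}
We may assume that $\bar x=0$ and $V(x)=1$. Put $t_B=V_B(x)$, $y_i=|x_i|$ and $s=\sum_iy_i$. Then $V(y)=1-s^2/n$. Applying (\ref{equ-2}) to $y$ and to $x$, we get
$$\gamma\leq\sum_Bc_Bq_B,\qquad\text{where }q_B=V_B(y)+t_Bs^2/n.$$
Fix $B$ and write $t=t_B$. Since $V_B(y)\leq t$ and $s^2\leq n$, we have $q_B\leq2t$.

For a second bound, let $s_1=\sum_{i\in B}y_i$. We have $s_1^2\geq\sum_{i\in B}y_i^2\geq t$ and $(s-s_1)^2\leq(n-b)(1-t)$. The Cauchy--Schwarz inequality with weights $(n\pm b)/2$ gives $s^2/n\leq2s_1^2/(n+b)+2(1-t)$. Since $1/b-2/(n+b)\geq\tau_B/2$, it follows that
$$q_B\leq1-\frac{s_1^2}b+\frac{s^2}n\leq t+3(1-t)-\frac{\tau_Bt}2.$$
Use the first bound for $t\leq1/2$ and the second for $t>1/2$. In both cases $q_B\leq t+6t(1-t)-\tau_Bt/2$. Combining $\gamma\leq\sum_Bc_Bq_B$ and $\gamma\leq\sum_Bc_Bt_B$ with weights $1/6$ and $5/6$, we obtain
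$$\gamma\leq\sum_Bc_B\big(1-(1-t_B)^2-\tau_Bt_B/12\big),$$
which is the assertion.
\end{proof}

A module $S^\alpha$ of level $k$ occurs in the functions on $k$-tuples of distinct vertices, and does not occur in those on $(k-1)$-tuples, by Young's rule \cite{Sagan}. So summation over any one coordinate annihilates it. Extending the functions by zero, we realize $S^\alpha$ as a space of harmonic $k$-linear forms on $\C^n$.

\begin{thm}\label{thm-2}
For every $k\geq3$ there is an integer $n(k)$ such that $\mu(\alpha)\geq\gamma$ for every $n\geq n(k)$, every weighted hypergraph on $[n]$ and every partition $\alpha$ of level $k$.
\end{thm}
\begin{proof}
In this proof $n\geq2k$, and $C$ denotes constants depending only on $k$. Suppose that $\mu(\alpha)<\gamma$, and put $r=1-\mu(\alpha)$, so that $0\leq1-\gamma<r\leq1$. There is a harmonic $k$-linear form $F\neq0$ such that
\begin{equation}\label{equ-8}
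\sum_Bc_BF(P_B\xi)=rF(\xi)\qquad\text{for all tensors }\xi.
\end{equation}
For $0\leq j\leq k$, let $K_j$ be the maximum of $|F|$ on the product tensors in which some $j$ factors are distinct standard basis vectors and every other factor $g$ has $V(g)\leq1$. Put $K_{k+1}=0$. Then $\|F\|=K_0\geq K_1\geq\cdots$. We shall prove that
\begin{equation}\label{equ-9}
K_j\leq C\eps^{1/2}K_0+C\eps^{-7}(\log n)K_{j+1}\qquad\text{for }0\leq j\leq k\text{ and }n^{-1/5}\leq\eps<1.
\end{equation}
This implies the theorem. Indeed, it gives $K_k\leq Cn^{-1/10}K_0$. If $K_{j+1}\leq Cn^{-\delta}K_0$ with $0<\delta\leq1/10$, then the choice $\eps=n^{-\delta/8}$ gives $K_j\leq Cn^{-\delta/16}K_0$. Thus $K_0\leq Cn^{-\delta}K_0$ for some $\delta=\delta(k)>0$, which is impossible for large $n$.

To prove (\ref{equ-9}), we may reorder the arguments of $F$ and consider $\xi_0=e_S\otimes g_{j+1}\otimes\cdots\otimes g_k$, where $S$ is a tuple of $j$ distinct vertices and $V(g_a)=1$. Let $B_1,B_2,\ldots$ be independent random sets with law $c$. Define $\nu_t$ and $h_t$ as in Lemma \ref{lem-3-1}, with $\nu_t=1$ and $h_t=0$ if $j=0$. Put
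$$g_{a,t}=p_{B_t}\cdots p_{B_1}g_a,\qquad\xi_t=\nu_t\otimes\bigotimes_{a>j}g_{a,t},\qquad m_t=V(h_t)+\sum_{a>j}V(g_{a,t}),$$
and let $D_t=F(P_{B_t}\xi_{t-1})-F(\xi_t)$. Note that $\nu_t$ is a probability measure on tuples of distinct vertices, that $m_t$ is nonincreasing, and that $1\leq m_0\leq k$. Let $T$ be the first time at which $m_t\leq\eps$.

By (\ref{equ-2}), $Z_t=r^{-t}m_t$ is a supermartingale and $\Pr(T>t)\leq k(1-\gamma)^t/\eps$. In particular $\E r^{-T}<\infty$. By (\ref{equ-8}), the process $r^{-t}F(\xi_t)+\sum_{s\leq t}r^{-s}D_s$ is a martingale. We estimate its two parts separately.

\vspace{0.2cm}
\noindent\textbf{Claim 4.} We always have $|D_t|\leq CK_{j+1}$ and $\sum_t|D_t|\leq C(\log n)K_{j+1}$. Moreover,
$$\E\sum_{t<T}r^{-t}|D_t|\leq C\eps^{-1}(\log n)K_{j+1}.$$
\begin{proof}
Put $B=B_t$ and $z_a=g_{a,t-1}-g_{a,t}$, so that $|z_a|\leq1$. Expanding as in Lemma \ref{lem-2-2}, and keeping each factor in its original position, we have
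$$D_t=\sum_{\emptyset\neq A\subseteq\{j+1,\ldots,k\}}F\Big(P_B\big(\nu_{t-1}\otimes\bigotimes_{a\in A}z_a\big)\otimes\bigotimes_{a>j,\ a\notin A}g_{a,t}\Big).$$
First replace $\nu_{t-1}$ by a single $e_I$, and expand each $z_a$ in the standard basis. Only distinct indices $i_a\in B\setminus I$ contribute, and the tensor $P_B(e_I\otimes\bigotimes_ae_{i_a})$ is the same for all of them. So the term is at most $K_{j+1}$ times the modulus of the sum (\ref{equ-3}) with $D=B\setminus I$. As $z_a$ sums to zero on $B$, its sum over $D$ has modulus at most $\sqrt k|z_a|$. The term is therefore at most $CK_{j+1}\prod_{a\in A}|z_a|$.

If $A=\{a\}$, we may replace $\nu_{t-1}$ by $\nu_{t-1}-\nu_t$, because $P_B(\nu_t\otimes z_a)=\nu_t\otimes p_Bz_a=0$. Altogether,
$$|D_t|\leq CK_{j+1}\Big(\sum_a|z_a|^2+\|\nu_{t-1}-\nu_t\|_1^2\Big).$$
The first term in the bracket is at most $m_{t-1}-m_t$. Since $\nu_t$ is the average of $\nu_{t-1}$ over a group, the relative entropy of $\nu_{t-1}$ with respect to $\nu_t$ equals the increase of Shannon entropy at step $t$. Pinsker's inequality gives $\sum_t\|\nu_{t-1}-\nu_t\|_1^2\leq2k\log n$. This proves the first two assertions.

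For $s\geq0$, let $T_s$ be the first time at which $|D_1|+\cdots+|D_t|>s$, and put $Z_\infty=0$. Then $\E Z_{T_s}\leq k$ by optional stopping, and
$$\sum_{t<T}r^{-t}|D_t|\leq\frac1\eps\sum_tZ_t|D_t|=\frac1\eps\int_0^{C(\log n)K_{j+1}}Z_{T_s}\,ds.$$
Taking expectations proves the last assertion.
\end{proof}

\noindent\textbf{Claim 5.} We have $\E\big[r^{-T}|F(P_{B_T}\xi_{T-1})|\big]\leq C\eps^{1/2}K_0+C\eps^{-7}K_{j+1}$.
\begin{proof}
Write $\tau=\tau_{B_T}$ and $U=|F(P_{B_T}\xi_{T-1})|$. Decompose $\nu_{T-1}$ by Lemma \ref{lem-3-1}. The entries of $h_{T-1}$ lie in $[0,1]$ and sum to $j$. By Lemma \ref{lem-2-1}, each resulting factor $\theta$ satisfies $V(p_{B_T}\theta)\leq C(m_T+\tau)$ and $V_{B_T}(\theta)\leq k$. The factors $g_{a,T-1}$ satisfy the same bounds. So Lemma \ref{lem-2-2} gives
$$U\leq CK_0(m_T+\tau)^{k/2}.$$
Alternatively, we can use $U\leq|F(\xi_T)|+|D_T|$ and decompose $\nu_T$. Since $|h_T|^2=V(h_T)+j^2/n$, this gives
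$$U\leq CK_0(m_T+1/n)^{k/2}+CK_{j+1}.$$
Use the first estimate if $\tau\leq\eps^5$, and the second if $\tau>\eps^5\geq1/n$. Since $k\geq3$ and $m_T\leq\eps$, in both cases
\begin{equation}\label{equ-10}
U\leq CK_0\big(\eps^{1/2}m_T+\eps^{5/2}\tau\big)+CK_{j+1}\eps^{-5}\tau.
\end{equation}

We know that $\E[r^{-T}m_T]\leq k$. By Lemma \ref{lem-3-2}, applied to the vector-valued function $(h_t,g_{j+1,t},\ldots,g_{k,t})$, the process
$$r^{-t}m_t^2+\frac1{12}\sum_{s\leq t}r^{-s}\tau_{B_s}m_{s-1}(m_{s-1}-m_s)$$
is a nonnegative supermartingale. Since $m_{T-1}>\eps$, either $m_T\geq\eps/2$ or $m_{T-1}(m_{T-1}-m_T)\geq\eps^2/2$. So its value at time $T$ is at least $r^{-T}\tau\eps^2/24$. Hence $\E[r^{-T}\tau]\leq24k^2\eps^{-2}$, and the claim follows from (\ref{equ-10}).
\end{proof}

By Claim 4, the martingale stopped at $T$ is bounded by a fixed multiple of $r^{-T}$, which is integrable. Therefore
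$$F(\xi_0)=\E\big[r^{-T}F(P_{B_T}\xi_{T-1})\big]+\E\sum_{t<T}r^{-t}D_t.$$
Claims 4 and 5 now give (\ref{equ-9}), and the proof is complete.
\end{proof}

\section{The second largest eigenvalue of $\mathrm{Cay}(S_n,c)$}\label{s-4}
It remains to consider level two. Let $n\geq4$ and keep $|c|=1$. The modules $S^{(n-2,1,1)}$ and $S^{(n-2,2)}$ consist, respectively, of the antisymmetric and the symmetric real $n\times n$ matrices $F$ with zero diagonal and zero row sums. These are harmonic bilinear forms. Let $\bar F_B$ be the mean of $F_{ij}$ over distinct $i,j\in B$. For $g,g'\in\mathbb R^n$, the expansion in Lemma \ref{lem-2-2} reads
\begin{equation}\label{equ-11}
F(P_B(g\otimes g'))=F(p_Bg\otimes p_Bg')-\bar F_B\,\langle g-p_Bg,\,g'-p_Bg'\rangle.
\end{equation}

\begin{lem}\label{lem-4-1}
For every weighted hypergraph, $\mu(n-2,1,1)\geq\gamma$.
\end{lem}
\begin{proof}
Let $F$ be an eigenvector for $\mu=\mu(n-2,1,1)$, and choose unit vectors $g,g'$ with $F(g\otimes g')=\|F\|$. By antisymmetry, $\bar F_B=0$. So (\ref{equ-11}) and (\ref{equ-2}) give $1-\mu\leq\frac12\sum_Bc_B(V(p_Bg)+V(p_Bg'))\leq1-\gamma$.
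\end{proof}

\begin{lem}\label{lem-4-2}
For every weighted hypergraph, $\mu(n-2,2)\geq\big(1-\frac{\log(12\log n)}{\log n}\big)\gamma$.
\end{lem}
\begin{proof}
Suppose that $\mu=\mu(n-2,2)=(1-\eps)\gamma<\gamma$. Let $F$ be a corresponding eigenvector with $\|F\|=1$, and let $K=\max_{i,j}|F_{ij}|\leq1$. Choose a unit vector $g\perp\one$ with $|F(g\otimes g)|=1$. By (\ref{equ-11}) and (\ref{equ-2}),
$$1-\mu\leq1-(1-K)\sum_Bc_BV_B(g)\leq1-(1-K)\gamma,$$
so $K\geq\eps$. Now start the process of Section \ref{s-3} from a pair $S$ at which $|F|$ equals $K$. By Lemma \ref{lem-3-1},
$$(1-\mu)^tK=|\E F(\nu_t)|\leq2\,\E|h_t|^2\leq4(1-\gamma)^t+8/n.$$
Averaging over a Poisson variable $t$ with mean $\gamma^{-1}\log n$ gives $\eps n^\eps\leq12$. If $\eps$ exceeded $\log(12\log n)/\log n$, we would have $n^\eps>12\log n$ and $\eps>1/\log n$, a contradiction.
\end{proof}

\begin{lem}\label{lem-4-3}
If any two hyperedges of different sizes share at most one vertex, then $\mu(n-2,2)\geq\gamma$.
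\end{lem}
\begin{proof}
We may assume $\gamma>0$. Let $F\in S^{(n-2,2)}$ have rows $F_i$, and use the Hilbert--Schmidt inner product. Put $R=\sum_i\sum_{B\not\ni i}c_BV_B(F_i)$. Separating the entries with one index in $B$ from those with two, we get
\begin{equation}\label{equ-12}
\langle F,LF\rangle\geq2R+\sum_i\sum_{B\ni i}c_BV_{B\setminus\{i\}}(F_i).
\end{equation}
For $i\in B$, let $a_{iB}$ be the mean of $F_i$ on $B\setminus\{i\}$. Put $m_B=c_B(b-1)/b$ and $W_i=\sum_{B\ni i}m_B>0$. Let $g_i$ be the row $F_i$ with its $i$th entry replaced by $W_i^{-1}\sum_{B\ni i}m_Ba_{iB}$. The other entries have mean zero, so $V(g_i)\geq|F_i|^2$. Moreover,
\begin{equation}\label{equ-13}
\sum_i\sum_Bc_BV_B(g_i)=R+\sum_i\sum_{B\ni i}c_BV_{B\setminus\{i\}}(F_i)+\sum_i\ell_i,
\end{equation}
where
$$\ell_i=\sum_{B\ni i}m_B(g_i(i)-a_{iB})^2=\frac1{2W_i}\sum_{B,B'\ni i}m_Bm_{B'}(a_{iB}-a_{iB'})^2.$$
In view of (\ref{equ-2}), (\ref{equ-12}) and (\ref{equ-13}), it suffices to prove that $\sum_i\ell_i\leq R$.

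Two distinct hyperedges $B,B'$ through $i$ either have the same size or meet only in $i$. In both cases, $(|B|-1)(|B'|-1)(a_{iB}-a_{iB'})^2$ equals $|B\setminus B'||B'\setminus B|$ times the squared difference of the means of $F_i$ on $B\setminus B'$ and on $B'\setminus B$. This is at most
$$\sum_{j\in B\setminus B'}\ \sum_{l\in B'\setminus B}(F_{ij}-F_{il})^2.$$
Let $w_{ij|l}$ be the sum of $c_B/|B|$ over the sets $B$ which contain $i,j$ but not $l$. Since $W_i\geq w_{ij|l}+w_{il|j}$, we obtain, with $0/0=0$,
$$\ell_i\leq\sum_{\{j,l\}\not\ni i}\frac{w_{ij|l}\,w_{il|j}}{w_{ij|l}+w_{il|j}}(F_{ij}-F_{il})^2,\qquad R=\sum_i\sum_{\{j,l\}\not\ni i}w_{jl|i}(F_{ij}-F_{il})^2.$$

We compare the contributions of one triple, say $\{1,2,3\}$. Put $\omega_1=w_{23|1}$ and $d_1=F_{12}-F_{13}$, and define $\omega_2,\omega_3,d_2,d_3$ cyclically. The triple contributes $R_0=\sum_i\omega_id_i^2$ to $R$. Let $\Omega=\omega_1\omega_2+\omega_2\omega_3+\omega_3\omega_1$. If $\Omega=0$, the triple contributes nothing to the bound for $\sum_i\ell_i$. Otherwise, from $d_1+d_2+d_3=0$ we get
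$$R_0\geq\Big(\omega_1+\frac{\omega_2\omega_3}{\omega_2+\omega_3}\Big)d_1^2,\qquad\text{and hence}\qquad\frac{\omega_2\omega_3}{\omega_2+\omega_3}d_1^2\leq\frac{\omega_2\omega_3}\Omega R_0.$$
Adding the three cyclic versions shows that its contribution is at most $R_0$, as required.
\end{proof}

We are now ready to state the main theorem.

\begin{thm}\label{thm-3}
There is an absolute constant $n_0$ such that the following hold for every $n\geq n_0$ and every weighted hypergraph $c$ on $[n]$.
\begin{enumerate}[(i)]
\item We have $\mu(\alpha)\geq\gamma$ for all $\alpha\neq(n),(n-2,2)$. Hence
$$\lambda_2(\mathrm{Cay}(S_n,c))=|c|-\min\{\gamma,\ \mu(n-2,2)\},$$
which is the second largest eigenvalue of $\sum_Bc_BP_B$ acting on the $2$-subsets of $[n]$.
\item The spectral gap of $\mathrm{Cay}(S_n,c)$ lies between $\big(1-\frac{\log(12\log n)}{\log n}\big)\gamma$ and $\gamma$.
\item If any two hyperedges of different sizes share at most one vertex, then $\lambda_2(\mathrm{Cay}(S_n,c))=|c|-\gamma$.
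\end{enumerate}
\end{thm}
\begin{proof}
All statements are homogeneous in $c$, so the normalization $|c|=1$ is harmless. Take $n_0\geq4$ with $n_0\geq n(k)$ for all $3\leq k<k_0$. Theorems \ref{thm-1} and \ref{thm-2} cover every level $k\geq3$, and Lemma \ref{lem-4-1} covers $(n-2,1,1)$. The permutation module on $2$-subsets is $S^{(n)}\oplus S^{(n-1,1)}\oplus S^{(n-2,2)}$, so (i) follows. Parts (ii) and (iii) follow from (i) together with Lemmas \ref{lem-4-2} and \ref{lem-4-3}.
\end{proof}

For $n\geq n_0$, Theorem \ref{thm-3} reduces Caputo's conjecture to the following question about two particles, with which we close.

\begin{prob}
Does $\mu(n-2,2)\geq\gamma$ hold for every weighted hypergraph on $[n]$?
\end{prob}

\end{document}
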